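\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\A}{\mathcal A}\newcommand{\B}{\mathcal B}\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}\newcommand{\G}{\mathcal G}\newcommand{\I}{\mathcal I}
\newcommand{\W}{\mathcal W}\newcommand{\K}{\mathcal K}
\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\se}{\mathbb S}
\newcommand{\perf}{\operatorname{perf}}\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ch}{\operatorname{ch}}\newcommand{\op}{\mathrm{op}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Fractional Calabi-Yau categories and the noncommutative Hodge conjecture}
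\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We combine categories with graded hom spaces and categories with group actions to build smooth and proper dg categories which are fractional Calabi-Yau. They contain the product of a projective variety with $\Gm$ as an open piece, and yet the class $dt/t$ extends over them. We deduce that three conjectures on smooth and proper dg categories over $\CC$ are false: the rational Hodge conjecture, the standard conjecture of type D, and the nilpotence conjecture. The classical conjectures for projective varieties are not affected.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper asks how closely a category with a periodic Serre functor resembles a projective variety. We construct such categories, smooth and proper over $\CC$, for which the categorical forms of three well-known conjectures on algebraic cycles fail.

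\subsection*{Serre functors of finite order}

Following Kontsevich, a category is called fractional Calabi-Yau if a power of its Serre functor $\se$ is a power of the suspension $\Sigma$. Grant showed that a $d$-representation finite algebra has this property exactly when the graded Nakayama automorphism of its preprojective algebra has finite order, and asked whether this always happens \cite{grant}. The question goes back to Herschend and Iyama, who proved the property up to a twist by an algebra automorphism \cite{hi}; see also \cite{cdim}.

For a smooth projective variety, the corresponding statement is that a numerically trivial canonical bundle is torsion. This is a theorem, and it is proved using Hodge theory \cite{kaw,cp}. So one would like to know how much Hodge theory a fractional Calabi-Yau category has.

We do not answer the question of Herschend, Iyama, and Grant. What we prove is that the expected Hodge theory is not there. Our examples are built from the two kinds of graded category studied in \cite{grant}.

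\subsection*{Cycles on dg categories}

Let $\D$ be a smooth and proper dg category over $\CC$. Its Hochschild homology, negative cyclic homology, and periodic cyclic homology play the roles of Hodge cohomology, the Hodge filtration, and de Rham cohomology. Kaledin proved that the Hodge-to-de Rham spectral sequence degenerates \cite{kal}. Blanc constructed topological K-theory groups $K^{\mathrm{top}}_*(\D)$, with a Chern character to $HP_*(\D)$ \cite{blanc}. Throughout, we tensor all K-groups with $\QQ$.

A \emph{Hodge class} is the image in $HH_0(\D)$ of an element of $HC^-_0(\D)$ whose image in $HP_0(\D)$ comes from $K_0^{\mathrm{top}}(\D)$. A class in $K_0(\D)$ is \emph{numerically trivial} if it lies in the kernel of the Euler form. The following have been conjectured for all such $\D$.
\begin{itemize}
\item[(H)] Every Hodge class is the Chern character of an element of $K_0(\D)$. This was formulated by Lin \cite{lin}, following the programme of Katzarkov, Kontsevich, and Pantev \cite{kkp}.
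\item[(D)] Every numerically trivial class has zero Chern character in $HP_0(\D)$. This is due to Marcolli and Tabuada \cite{mt}.
\item[(V)] Every numerically trivial class $\alpha$ satisfies $\alpha^{\boxtimes r}=0$ in $K_0(\D^{\otimes r})$ for some $r$. This is due to Bernardara, Marcolli, and Tabuada \cite{bmt}.
\end{itemize}
For derived categories of smooth projective varieties these are the conjectures of Hodge, Grothendieck, and Voevodsky. Perry studied (H) for admissible subcategories of such categories \cite{perry}, and Lin proved it for connective dg algebras. The closest negative result we know is Efimov's disproof of Kontsevich's degeneration conjectures for categories which are only smooth or only proper \cite{efi}.

\subsection*{Description of main results}

Let $Y$ be a connected smooth projective variety of dimension $e$ with trivial canonical bundle. Each autoequivalence $f$ of $\perf Y$ rescales the isomorphism $\se\cong\Sigma^e$ by a number $\chi(f)$: see Section \ref{ss:char}. Our first result is a construction.

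\begin{thma}
Let $g\geq1$, and let $a_1,b_1,\ldots,a_g,b_g$ be autoequivalences of $\perf Y$ whose commutators satisfy
\begin{equation}\label{eq:rel}
[a_g,b_g]\cdots[a_1,b_1]\cong\Sigma^{-8g}.
\end{equation}
Then for each $q\in\CC^\times$ there is a smooth and proper dg category $\C_q$ with a localisation
\[\C_q\to\perf(Y\times\Gm).\]
If $m$ is even and $\chi(a_j)^m=\chi(b_j)^m=1$ for all $j$, then the Serre functor of $\C_q$ satisfies $\se^m\cong\Sigma^{m(e+1)}$.
\end{thma}

We think of $\C_q$ as a compactification of $Y\times\Gm$. Let $t$ be the coordinate on $\Gm$. In a compactification by a smooth variety, no nonzero class of the form $v\,dt/t$ extends. We find data as above for which such a class does extend over $\C_q$, for suitable $q$. This gives our main result.

\begin{thmb}
There are smooth and proper fractional Calabi-Yau dg categories $\D$ and $\D'$ over $\CC$ such that:
\begin{itemize}
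\item[(a)] $\D$ has a Hodge class which is not in the $\CC$-linear span of the Chern characters of its objects;
\item[(b)] $K_0(\D')$ has a numerically trivial class with nonzero Chern character in $HP_0(\D')$.
\end{itemize}
The conjectures (H), (D), and (V) are all false.
\end{thmb}

The picture behind Theorem A is the Fukaya category of a closed surface, with coefficients in a flat bundle of categories. The categories of surfaces with boundary are those of Haiden, Katzarkov, and Kontsevich \cite{hkk}. The idea of gluing them along their ends is due to Lee \cite{lee} and to Pascaleff and Sibilla \cite{ps}. For a closed surface of genus at least $2$ the result is only periodically graded, because the Euler class is nonzero. The relation \eqref{eq:rel} cancels this class. That flat symplectic bundles can carry such a class is classical \cite{meyer}, and our examples are in the spirit of the non-K\"ahler symplectic Calabi-Yau manifolds of Fine and Panov \cite{fp}. The proofs below are algebraic and use no symplectic geometry.

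\subsection*{Summary of contents}

Section \ref{s:graded} defines the twisted product of a hom-graded category and an equivariant category. In Section \ref{s:ends} we use it to build a smooth category with two ends, each a copy of $Y\times\Gm$. In Section \ref{s:glue} we glue two copies of this category and prove Theorem A. Section \ref{s:k} constructs classes in $K_1$ and $K_{-1}$ of the result. In Section \ref{s:apps} we take $Y$ to be a power of an elliptic curve and prove Theorem B.

\section{Graded dg categories}\label{s:graded}

\emph{Convention:} dg categories are $\CC$-linear and are considered up to Morita equivalence. Tensor products, hom complexes, and pullbacks are derived. K-theory is nonconnective, and $\{c\}\in K_1$ is the class of a unit $c$.

\subsection{Localisations}

We write $D(\B)$ for the derived category of $\B$ and $\B^*$ for the linear dual of the diagonal bimodule. If $\B$ is smooth, we write $\B^!=\Hom_{\B^e}(\B,\B^e)$. If $\B$ is smooth and proper, then $\B^*$ gives the Serre functor and $\B^!$ gives its inverse. Isomorphisms of functors are always isomorphisms of bimodules.

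A dg functor $\B\to\B'$ is a \emph{localisation} if it identifies $\perf\B'$ with the idempotent completion of the quotient of $\perf\B$ by its kernel. We use three standard facts.
\begin{itemize}
\item[(L1)] A localisation gives long exact sequences in $K_*$ and $HP_*$, compatible with the Chern character \cite{sch,k-cyc}. If $\B$ is smooth then so is $\B'$, and $\B'^!\cong\B'\otimes_\B\B^!\otimes_\B\B'$ canonically \cite{k-dcy}.
\item[(L2)] Let $\B$ be a dg algebra and let $z\in H^0\B$ be central in $H^*\B$. The quotient of $\B$ by the cone of $z$ has cohomology $(H^*\B)[z^{-1}]$. Its modules are the $\B$-modules on whose cohomology $z$ is invertible. We call these modules \emph{local}.
\item[(L3)] Let $\W_1\to\I\leftarrow\W_2$ be localisations, and let $\C$ be the pullback of the categories of perfect modules. Then $\C\to\W_1$ is a localisation with the same kernel as $\W_2\to\I$, and symmetrically. We have
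\[D(\C)\simeq D(\W_1)\times_{D(\I)}D(\W_2)\quad\text{and}\quad\W_1\otimes_\C\W_2\cong\I.\]
So there are Mayer-Vietoris sequences in $K_*$ and $HP_*$. The same holds after tensoring with another dg category. See \cite{tt,nee,tamme}.
\end{itemize}

\subsection{Twisted products}

Let $F$ be a group. As in \cite{asa,grant}, a dg category $B$ is \emph{hom-graded} if its hom complexes decompose as $\bigoplus_{f\in F}B^f(P,Q)$, with $B^{f'}\circ B^f\subseteq B^{f'f}$. We call $f$ the \emph{weight}, to distinguish it from the cohomological degree. A dg category $\G$ is \emph{equivariant} if $F$ acts on it strictly.

\begin{definition}
The \emph{twisted product} $B\#\G$ has as objects the pairs $(P,X)$, with $P\in B$ and $X\in\G$. Its hom complexes are
\[\Hom\big((P,X),(Q,X')\big)=\bigoplus_{f\in F}B^f(P,Q)\otimes\G(fX,X').\]
If $\beta$ has weight $f$, then $(\beta\otimes u')(\alpha\otimes u)=\pm\beta\alpha\otimes(u'\circ f(u))$, with the Koszul sign.
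\end{definition}

This is again hom-graded. The same formula gives a bimodule $M\#N$ from a graded $B$-bimodule $M$ and an equivariant $\G$-bimodule $N$. A twisted complex $S$ over $B$ is \emph{graded} if its terms are given weights which make the differential homogeneous of trivial weight. Then $(S,X)$ is a twisted complex over $B\#\G$, in which a term $P$ of weight $f$ becomes $(P,fX)$.

\begin{lemma}\label{lem:twist}
\begin{itemize}
\item[(a)] We have $(M\#N)\otimes(M'\#N')\cong(M\otimes M')\#(N\otimes N')$. If $B$ and $\G$ are proper, then $(B\#\G)^*\cong B^*\#\G^*$.
\item[(b)] Let $B\to B'$ be the Drinfeld quotient \cite{dri} by some graded twisted complexes $S$. Then $B\#\G\to B'\#\G$ is a localisation, with kernel generated by the objects $(S,X)$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (a) follows by expanding the direct sums and using the isomorphisms $N(X,X')\cong N(fX,fX')$. For (b), the cone of $B(-,P)\to B'(-,P)$ is built from shifts of the complexes $S$, by sums and homogeneous extensions. So the cone of the corresponding map for $(P,X)$ is built from the objects $(S,X')$. These objects are contractible in $B'\#\G$. The two properties characterise the quotient.
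\end{proof}

\subsection{Serre functors and characters}\label{ss:char}

From now on $\G$ is a dg model of $\perf Y$, with $Y$ as in Theorem A. The bimodule morphisms $\Sigma^e\G\to\G^*$ form a line, whose nonzero elements are isomorphisms. Autoequivalences commute canonically with the Serre functor, so each autoequivalence $f$ acts on this line by a scalar $\chi(f)$. The function $\chi$ is a character, and it is trivial on $\Sigma^2$.

Our group $F$ will be free. So any assignment of autoequivalences to its generators is realised by a strict action on some model $\G$. Likewise, an isomorphism of equivariant bimodules exists as soon as there is a bimodule isomorphism which commutes with each generator in the derived category. Hence, if $m$ is even and $\chi^m$ is trivial on $F$, we have
\begin{equation}\label{eq:equivserre}
(\G^*)^{\otimes m}\cong\Sigma^{me}\G\quad\text{as equivariant bimodules.}
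\end{equation}

\section{A category with two ends}\label{s:ends}

\subsection{A gentle category}

Put $n=4g+2$. Let $A$ be the category with objects $P_1,\ldots,P_n$ and arrows
\[x_i,y_i:P_i\to P_{i+1}\qquad(1\leq i<n),\]
all of degree $0$, subject to $x_{i+1}y_i=y_{i+1}x_i=0$. An \emph{$x$-path} is a composite of $x$-arrows, written $x^r$, and similarly for $y$. Let $F$ be the free group on $\beta_1,\ldots,\beta_{n-1}$. We give $x_i$ trivial weight and $y_i$ weight $\beta_i$.

Consider the two complexes with alternating arrows
\begin{align*}
S_y&=\big(P_1\xrightarrow{x_1}P_2\xrightarrow{y_2}P_3\to\cdots\xrightarrow{x_{n-1}}P_n\big),\\
S_x&=\big(P_1\xrightarrow{y_1}P_2\xrightarrow{x_2}P_3\to\cdots\xrightarrow{y_{n-1}}P_n\big).
\end{align*}
Here $P_i$ lies in degree $i$ and has the weight of the path from $P_1$ to $P_i$. For either complex, we write $\iota_i$ and $\pi_i$ for the inclusion of and projection to the term $P_i$. The maps $\iota_n$ and $\pi_1$ are closed.

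Let $W$ be the Drinfeld quotient of $A$ by $S_x$ and $S_y$, with contracting homotopies $h_x$ and $h_y$. As $\pi_1\iota_n=0$, we get closed morphisms
\[x_n=\pi_1h_x\iota_n,\qquad y_n=\pi_1h_y\iota_n\]
from $P_n$ to $P_1$. Both have degree $n-2$. Their weights are $(\beta_{n-1}\cdots\beta_3\beta_1)^{-1}$ and $(\beta_{n-2}\cdots\beta_4\beta_2)^{-1}$ respectively. We now read the indices modulo $n$, so that paths may wind around the cycle.

The next lemma is a case of the description of wrapped Fukaya categories in \cite{hkk}. We include a proof.

\begin{lemma}\label{lem:basis}
The identities, the $x$-paths, and the $y$-paths form a basis of $H^*W$. The composite of an $x$-arrow and a $y$-arrow, in either order, is zero in $H^*W$.
\end{lemma}
\begin{proof}
The complex $\Hom(P_i,S_y)$ has a basis of paths starting at $P_i$, and its differential appends the next arrow of $S_y$. This matches the paths in pairs, except for the $y$-path to $P_n$. So its cohomology is spanned by $\iota_ny^{n-i}$. Dually, the cohomology of $\Hom(S_y,P_j)$ is spanned by $y^{j-1}\pi_1$.

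Thus $S_y$ is a shift of the module which is one-dimensional at each object, with the $y$-arrows acting bijectively and the $x$-arrows acting by zero. Mapping $S_x$ and $S_y$ into this module shows that $\Hom(S_x,S_y)$ is acyclic, and that $\Hom(S_y,S_y)$ has cohomology spanned by the identity and $\theta=\iota_ny^{n-1}\pi_1$. We have $\theta^2=0$. The same statements hold with $x$ and $y$ exchanged.

Now filter $W(P_i,P_j)$ by the number of occurrences of $h_x$ and $h_y$. The first page of the spectral sequence consists of $A(P_i,P_j)$ and two bar complexes, each computing $\operatorname{Tor}^{\CC[\theta]/\theta^2}(\CC,\CC)$. The homology of the bar complex for $S_y$ has basis
\[y^{j-1}\pi_1h_y(\theta h_y)^r\iota_ny^{n-i}\qquad(r\geq0).\]
These elements are exactly the $y$-paths which pass through $y_n$. They are cycles in $W$, so they support no differentials. The same goes for $S_x$, and this proves the first statement.

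In $S_y$ we have $\iota_nx_{n-1}=\pm d(\iota_{n-1})$. So $y_nx_{n-1}$ is cohomologous to $\pm\pi_1\iota_{n-1}$, which is zero. Similarly, $x_1y_n$ is cohomologous to $\pm\pi_2\iota_n=0$. The relations involving $x_n$ are symmetric, and the others hold in $A$.
\end{proof}

The following is an instance of a relative Calabi-Yau structure in the sense of \cite{bd}.

\begin{lemma}\label{lem:serreA}
The Serre functor of $A$ restricts to an autoequivalence of the thick subcategory generated by $S_x$ and $S_y$. The bimodule it induces on $W$ is isomorphic to $\Sigma W$, as a graded bimodule.
\end{lemma}
\begin{proof}
Map $A$ to the product of matrix algebras $M_n(\CC)\times M_n(\CC)$ by
\[x_i\mapsto(E_{i+1,i},0),\qquad y_i\mapsto(0,E_{i+1,i}).\]
This identifies $A$ with the pairs of lower triangular matrices having the same diagonal. That subspace is its own orthogonal for the invariant form $\operatorname{tr}(ab)-\operatorname{tr}(a'b')$. So we have an exact sequence of graded bimodules
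\[0\to A\to M_n(\CC)\times M_n(\CC)\to A^*\to0.\]
Tensoring any object $X$ with the middle term gives a sum $S$ of shifts of $S_x$ and $S_y$. So there is a natural triangle $X\to S\to\se X\to\Sigma X$, and both claims follow.
\end{proof}

\subsection{Twisting}

Let $F$ act on $\G$ as follows. The generator $\beta_{n-1}$ acts as $\Sigma^{4g}$, and for $1\leq j\leq g$ the generators
\[\beta_{4j},\ \beta_{4j-1},\ \beta_{4j-2},\ \beta_{4j-3}\quad\text{act as}\quad a_j,\ b_j,\ a_j^{-1},\ b_j^{-1}.\]
The loops $x^n$ and $y^n$ at $P_1$ have degree $n-2$ and weights
\[\xi=(\beta_{n-1}\cdots\beta_3\beta_1)^{-1},\qquad
\eta=(\beta_{n-2}\cdots\beta_4\beta_2)^{-1}\beta_{n-1}\beta_{n-2}\cdots\beta_1.\]
So $\xi$ acts as $\Sigma^{-4g}$, and $\eta$ acts as $\Sigma^{4g}[a_g,b_g]\cdots[a_1,b_1]$. By \eqref{eq:rel}, both act as $\Sigma^{2-n}$. This is the only place where we use \eqref{eq:rel}.

Put $\A=A\#\G$ and $\W=W\#\G$. The category $\A$ is proper and is glued from $n$ copies of $\G$, so it is smooth \cite{ls}. By Lemma \ref{lem:twist}(b), $\W$ is a localisation of $\A$, so it is smooth too. Fix a generator $G$ of $\perf Y$. Then $P=\bigoplus_i(P_i,G)$ generates $\W$, and we identify $\W$ with the endomorphism dg algebra of $P$ when convenient.

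Fix isomorphisms $\xi\cong\Sigma^{2-n}\cong\eta$. Tensoring them with the two loops gives degree $0$ endomorphisms $t_x$ and $t_y$ of each object $(P_1,X)$. The loops at $P_i$ have conjugate weights, so conjugating our isomorphisms defines $t_x$ and $t_y$ on $(P_i,X)$.

These endomorphisms are central in $H^*\W$. They commute with morphisms of $\G$ by naturality, and with $x_i$ and $y_i$ for $i<n$ by construction. They commute with $x_n$ and $y_n$ because conjugation by an even shift does not change our isomorphisms. We have $t_xt_y=0$. Put $z=t_x+t_y$.

\subsection{The ends}

Let $\rho:\W\to\I$ be the quotient by the cone of $z$, and write $\gamma_i=\beta_{i-1}\cdots\beta_1$.

\begin{proposition}\label{prop:ends}
\begin{itemize}
\item[(a)] $H^*\W(P,P)$ is a finitely generated $\CC[z]$-module.
\item[(b)] We have $\I=\I_x\times\I_y$, where $\I_x$ is obtained by inverting the $x_i$ and $\I_y$ by inverting the $y_i$. Each factor is equivalent to $\perf(Y\times\Gm)$. Under these equivalences $z$ becomes $t$, and
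\[\rho(P_i,X)\cong(X\boxtimes\mathcal O,\ \gamma_i^{-1}X\boxtimes\mathcal O).\]
\item[(c)] Suppose that $m$ is even and $\chi^m$ is trivial on $F$. Then there is an isomorphism $(\W^!)^{\otimes m}\cong\Sigma^{-m(e+1)}\W$. On each factor of $\I$ it is given by a constant multiple of $(\omega\wedge dt/t)^{\otimes m}$, where $\omega$ is a volume form on $Y$.
\end{itemize}
\end{proposition}
\begin{proof}
By Lemma \ref{lem:basis}, $H^*\W(P,P)$ is a sum of finite-dimensional spaces, one for each path. Multiplication by $t_x$ maps the summand of an $x$-path isomorphically to the summand of the path which is $n$ steps longer. The same holds for $t_y$. This gives (a).

After inverting $z$, the elements $t_x/z$ and $t_y/z$ are complementary central idempotents. So $\I$ splits as a product of the localisations at $t_x$ and at $t_y$. Inverting $t_x$ is the same as inverting all the $x_i$. In $\I_x$, every object $(P_i,X)$ is therefore isomorphic to $(P_1,X)$.

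The loop $x^n$ gives a dg functor $\CC[x^n]\#\G\to\W$. By (L2) and Lemma \ref{lem:basis}, it becomes fully faithful after inverting the loop. So $\I_x$ is the orbit category of $\G$ by $\Sigma^{n-2}\xi$. This functor is isomorphic to the identity, so the orbit category is $\G\otimes\CC[t^{\pm1}]$. The argument for $\I_y$ is the same, except that $y^{i-1}$ identifies $(P_i,X)$ with $(P_1,\gamma_i^{-1}X)$. This gives (b).

By Lemmas \ref{lem:twist} and \ref{lem:serreA}, the Serre functor of $\A$ descends to $\W$ and induces $\Sigma W\#\G^*$ there. By (L1), this is inverse to $\W^!$. Now \eqref{eq:equivserre} gives the isomorphism in (c), and it is homogeneous of trivial weight.

For $V=Y\times\Gm$, the bimodule $(\perf V)^!$ is given by $\Sigma^{-e-1}\omega_V^{-1}$. So on each end, our isomorphism is a trivialisation of $\omega_V^{\otimes m}$. Being homogeneous, it is invariant under the automorphisms of $\W$ given by characters $\psi:F\to\CC^\times$. Such an automorphism multiplies $t$ by $\psi(\xi)$ on the first end and by $\psi(\eta)$ on the second. Both $\xi$ and $\eta$ are nontrivial in the abelianisation of $F$, so these scalars take all values. Hence each trivialisation is $\Gm$-invariant, and so has the stated form.
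\end{proof}

\section{Gluing}\label{s:glue}

For $q\in\CC^\times$, let $\sigma_q$ be the autoequivalence of $\I$ given by $t\mapsto q/t$ on $\I_x$ and by $t\mapsto1/t$ on $\I_y$.

\begin{definition}
The category $\C_q$ is the pullback of
\[\perf\W\xrightarrow{\ \rho\ }\perf\I\xleftarrow{\ \sigma_q\rho\ }\perf\W.\]
We call the two copies of $\W$ its \emph{charts}.
\end{definition}

By (L3), passing to the first chart and then to $\I_x$ gives a localisation
\[j:\C_q\to\perf(Y\times\Gm).\]
The next three propositions complete the proof of Theorem A.

\subsection{Smoothness}

\begin{proposition}\label{prop:smooth}
The category $\C_q$ is smooth.
\end{proposition}
\begin{proof}
By (L3), the derived category of $\C_q$-bimodules is a finite limit of the bimodule categories of pairs of charts and of their overlaps. So a bimodule is compact if its restrictions to the four pairs of charts are compact. Two restrictions of the diagonal are the diagonal of $\W$, which is compact. The other two are the graph $\Gamma$ of $\sigma_q$, regarded as a $\W$-bimodule.

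Put $R=\W\otimes\W^{\op}$ and $R'=\I\otimes\I^{\op}$. The element
\[Z=(z\otimes z-q)(z\otimes z-1)\]
is central in $H^*R$. Let $L$ be the cone of $Z:R\to R$. As a polynomial in $z\otimes z$, the element $Z$ has nonzero constant term. So $z\otimes1$ and $1\otimes z$ act invertibly on the kernel and cokernel of $Z$ on $H^*R$. By (L2), $L$ is local in both variables, and hence $L\cong L\otimes_RR'$.

Now $\perf R'$ is the category of perfect complexes on a smooth variety, on which $Z$ is a function. The object $L\otimes_RR'$ is a generator tensored with the Koszul complex of $Z$. It therefore generates all perfect complexes supported on $Z=0$ \cite{tt,nee}, and $\Gamma$ is one of these. Restricting scalars, we see that $\Gamma$ lies in the thick subcategory of $D(R)$ generated by $L$. So $\Gamma$ is compact.
\end{proof}

\subsection{Properness}

The following argument works with vector spaces up to finite dimensions, as in Tate's theory of residues \cite{tate}.

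\begin{proposition}
The category $\C_q$ is proper.
\end{proposition}
\begin{proof}
Let $\mathcal Q$ be the idempotent completion of $D(\CC)/\perf\CC$. We must show that the hom complexes of $\C_q$ vanish in $\mathcal Q$.

By Proposition \ref{prop:ends}(a), the hom complexes between the cone of $z$ and any perfect $\W$-module have finite-dimensional cohomology. So the hom bifunctor of $\perf\W$, with values in $\mathcal Q$, descends along $\rho$ to a bifunctor $H_1$ on $\perf\I$. In the same way, the second chart gives a bifunctor $H_2$ by descent along $\sigma_q\rho$. Let $H$ be the hom bifunctor of $\perf\I$, with values in $\mathcal Q$. We have a natural transformation
\[\phi:H_1\oplus H_2\to H.\]
Every hom complex of $\C_q$ becomes in $\mathcal Q$ the fibre of a component of $\phi$. All three bifunctors are exact in each variable. So it is enough to show that $\phi$ is invertible on $(\rho P,\rho P)$.

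The object $\rho P$ is pulled back from two copies of $Y$, so it is fixed by $\sigma_q$. Its endomorphisms have cohomology $M[t^{\pm1}]$, with $M$ finite-dimensional. By Proposition \ref{prop:ends} and (L2), the map from $H^*\W(P,P)$ to $M[t^{\pm1}]$ has finite-dimensional kernel. Its image is a finitely generated $\CC[t]$-submodule which generates $M[t^{\pm1}]$ over $\CC[t^{\pm1}]$. So the image agrees with $M[t]$ up to finite dimensions. For the second chart, the image agrees with $M[t^{-1}]$ up to finite dimensions. Therefore the sum of the two maps has finite-dimensional kernel and cokernel.
\end{proof}

\subsection{The Serre functor}

\begin{proposition}
Suppose that $m$ is even and $\chi^m$ is trivial on $F$. Then $\se^m\cong\Sigma^{m(e+1)}$ on $\C_q$.
\end{proposition}
\begin{proof}
Extension of scalars commutes with duals of perfect modules. So $\C_q^!$ restricts to $\W^!$ on each chart, and to the dual of $\Gamma$ on each of the two mixed pairs of charts. The dual of $L$ is again a shift of a cone of $Z$. So the proof of Proposition \ref{prop:smooth} shows that the dual of $\Gamma$ is local in both variables.

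A $\C_q$-module comes from one chart exactly when its restriction to the other chart is local. It follows that $\C_q^!\otimes_{\C_q}\W\cong\W^!$ for each chart. In other words, $\se^{-1}$ is obtained by gluing the functors $\W^!$ on the two charts, along the canonical identification of their restrictions with $\I^!$. The same is then true of $\se^{-m}$.

Use the isomorphism of Proposition \ref{prop:ends}(c) on both charts. As $m$ is even, $(\omega\wedge dt/t)^{\otimes m}$ is invariant under $t\mapsto q/t$ for every $q$. So the two isomorphisms agree on $\I$, and they glue.
\end{proof}

\section{Classes in K-theory}\label{s:k}

As $Y$ is smooth, we have
\begin{equation}\label{eq:bass}
K_0(Y\times\Gm)=K_0(Y),\qquad K_1(Y\times\Gm)=K_1(Y)\oplus K_0(Y)\{t\}.
\end{equation}
In this section we assume that we are given a class $v\in K_0(Y)$ with the following properties.
\begin{itemize}
\item[(F1)] The class $v$ is fixed by $F$, and the Euler form $\langle v,v\rangle$ is nonzero.
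\item[(F2)] Each element of the coinvariants $K_1(Y)_F$ is represented by $v\{c\}$ for some $c\in\CC^\times$.
\item[(F3)] No nonzero class in the odd cohomology of $Y$ is fixed by $F$.
\end{itemize}

\subsection{Extending $dt/t$}

\begin{lemma}\label{lem:lift}
There is a class $\epsilon_0\in K_1(\W)$ whose image in $K_1(\I_x)$ is $v\{t\}$.
\end{lemma}
\begin{proof}
Let $\K$ be the kernel of $\W\to\I_x$. We must show that the boundary map $\partial:K_1(\I_x)\to K_0(\K)$ kills $v\{t\}$. Up to an overall sign, $\partial([X]\{t\})$ is the class of the cone of $t_x$ on $(P_1,X)$.

For $1\leq i\leq n$, let $c_i:K_0(Y)\to K_0(\K)$ send $[X]$ to the class of the cone of the arrow $x_i$ starting at $(P_i,X)$. Now $t_x$ is the composite of these $n$ arrows with an isomorphism. All the arrows have even degree, and $v$ is fixed by $F$. So
\[\partial(v\{t\})=\pm\sum_{i=1}^nc_i(v).\]

The complex $(S_y,X)$ is zero in $\W$. It is filtered by the cones of $x_1,x_3,\ldots,x_{n-1}$, all with even shifts. So $\sum_{i\text{ odd}}c_i(v)=0$.

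Let $S_{[r,s]}$ be the part of $S_x$ in degrees $r$ to $s$. As $S_x$ is zero in $W$, the map $\pi_1h_x$ identifies $S_{[2,n]}$ with $\Sigma^{-2}P_1$. Under this identification, the inclusion $\Sigma^{-n}P_n\to S_{[2,n]}$ becomes $\pm x_n$. So $S_{[2,n-1]}$ is an even shift of the cone of $x_n$. It is also filtered by the cones of $x_2,x_4,\ldots,x_{n-2}$, all with odd shifts. So $\sum_{i\text{ even}}c_i(v)=0$.
\end{proof}

Let $\partial:K_0(\I)\to K_{-1}(\C_q)$ now be the Mayer-Vietoris boundary map, and put
\[\delta_q=\partial(v,0)\in K_{-1}(\C_q).\]

\begin{proposition}\label{prop:classes}
There exists $q_0\in\CC^\times$ with the following properties.
\begin{itemize}
\item[(a)] There is a class $\epsilon\in K_1(\C_{q_0})$ with $j(\epsilon)\in v\{t\}+K_1(Y)$.
\item[(b)] For every $q$, we have $\{q/q_0\}\cdot\delta_q=0$ in $K_0(\C_q)$.
\end{itemize}
\end{proposition}
\begin{proof}
Using \eqref{eq:bass}, write $\rho(\epsilon_0)=(v\{t\},\,w\{t\}+b)$ with $w\in K_0(Y)$ and $b\in K_1(Y)$. Take $\epsilon_0$ on the first chart and $-\epsilon_0$ on the second. The difference of their restrictions to $\I$ is
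\begin{equation}\label{eq:obstr}
\rho(\epsilon_0)+\sigma_q\rho(\epsilon_0)=(v\{q\},\,2b).
\end{equation}

For $u\in K_1(Y)$, the functor $X\mapsto(P_i,X)$ gives a class in $K_1(\W)$ which restricts to $(u,\gamma_i^{-1}u)$. The elements $\gamma_i$ generate $F$, and $\gamma_1=1$. So every pair $(u,u')$ of elements of $K_1(Y)$ with the same image in $K_1(Y)_F$ is the restriction of a class in $K_1(\W)$.

By (F2), we can choose $q_0$ so that $v\{q_0\}$ and $2b$ have the same image in $K_1(Y)_F$. Choose $\epsilon_1\in K_1(\W)$ restricting to $(v\{q_0\},2b)$. Take $\epsilon_0-\epsilon_1$ on the first chart and $-\epsilon_0$ on the second. By \eqref{eq:obstr}, the difference of their restrictions is now $(v\{q/q_0\},0)$.

When $q=q_0$ this difference is zero, so the Mayer-Vietoris sequence gives the class $\epsilon$ in (a). For any $q$, exactness shows that the boundary map kills $(v\{q/q_0\},0)$. That map is $K_*(\CC)$-linear up to sign, which gives (b).
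\end{proof}

\subsection{The boundary class}

\begin{proposition}\label{prop:delta}
For every $q$, the Chern character of $\delta_q$ in $HP_{-1}(\C_q)$ is nonzero.
\end{proposition}
\begin{proof}
We first show that $HP_0(\A)\to HP_0(\W)$ is surjective. By Lemma \ref{lem:twist}(b) and the proof of Lemma \ref{lem:basis}, the kernel of $\A\to\W$ is a product of two categories of the form $(\CC[\theta]/\theta^2)\#\G$. Each is nonnegatively graded by powers of $\theta$, with $\G$ in degree zero. The Euler derivation acts trivially on periodic cyclic homology \cite{goo}, so each has the same $HP_*$ as $Y$. By (L1) and additivity, it is therefore enough to show that the following map is injective:
\[HP_{-1}(Y)^2\to HP_{-1}(\A)=HP_{-1}(Y)^n,\qquad
(u,u')\mapsto\big((-1)^i(f_iu+f_i'u')\big)_i.\]
Here $f_i$ and $f'_i$ are the weights of the term $P_i$ in $S_x$ and $S_y$.

Suppose that $(u,u')$ is in the kernel. Then $u'=-u$, and $f_iu=f_i'u$ for all $i$. In passing from $i$ to $i+1$, one of these two weights is unchanged and the other is multiplied by $\beta_i$. By induction, $u$ is fixed by every $\beta_i$. So $u=0$ by (F3).

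It follows from Proposition \ref{prop:ends}(b) that the image of $HP_0(\W)$ in $HP_0(\I)$ is spanned by the pairs $(u,\gamma_i^{-1}u)$, with $u\in HP_0(Y)$. These pairs are fixed by $\sigma_q$, so the second chart has the same image.

Let $\ell$ be the linear form on $HP_0(Y)$ given by the Mukai pairing with $\ch(v)$. By (F1), it is $F$-invariant and $\ell(\ch v)\neq0$. The form $(u,u')\mapsto\ell(u)-\ell(u')$ vanishes on the images of both charts, but not on $(\ch v,0)$. So the Mayer-Vietoris boundary of $(\ch v,0)$ is nonzero, and this boundary is $\ch(\delta_q)$.
\end{proof}

\section{Applications}\label{s:apps}

\subsection{An abelian surface}

Let $E=\CC/\ZZ[i]$, with origin $o$, and let $T=E\times E$, with coordinates $x$ and $y$. For a homomorphism $\lambda:T\to E$, put $L_\lambda=\lambda^*\mathcal O(o)$. Let $\Lambda$ be the group of isomorphism classes of autoequivalences of $\perf T$ generated by the following five elements:
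\begin{itemize}
\item the tensor product $a$ with $L_x$;
\item the spherical twist $b$ along $\mathcal O_E$, acting on the first factor;
\item pullback along two generators of $SL_2(\ZZ)$, chosen of finite order;
\item pullback $\kappa$ along $(x,y)\mapsto(ix,iy)$.
\end{itemize}
The element $\kappa$ is central in $\Lambda$.

\begin{lemma}\label{lem:comm}
The abelianisation of $\Lambda$ is finite, and $\Sigma^{-2}$ is a product of commutators in $\Lambda$.
\end{lemma}
\begin{proof}
We have $aba\cong bab$ and $(ab)^6\cong\Sigma^2$ \cite[Section 3d]{st}. So in the abelianisation, written additively, we have $a=b$ and $\Sigma^2=12a$.

The tensor products with $L_x$, $L_y$, $L_{x+y}$, and $L_{x-y}$ are all conjugate under $SL_2(\ZZ)$. As $\mathcal O(o)$ is symmetric, we also have
\begin{equation}\label{eq:par}
L_{x+y}\otimes L_{x-y}\cong L_x^{\otimes2}\otimes L_y^{\otimes2}.
\end{equation}
So $2a=4a$ in the abelianisation. Hence $2a=0$, and $\Sigma^2$ is trivial there. The other generators have finite order.
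\end{proof}

Put $v_0=[L_{y-ix}]-[L_{y+ix}]\in K_0(T)$.

\begin{lemma}\label{lem:v}
The class $v_0$ is fixed by $\Lambda$, and $\langle v_0,v_0\rangle\neq0$. For any smooth variety $Z$, the map $u\mapsto v_0\boxtimes u$ from $K_1(Z)$ to $K_1(T\times Z)_\Lambda$ is surjective.
\end{lemma}
\begin{proof}
The quotient $T/\langle\kappa\rangle$ is a rational surface. To see this, write the two factors as $s_k^2=r_k^3-r_k$ for $k=1,2$, with $\kappa$ acting by $(r_k,s_k)\mapsto(-r_k,is_k)$. The functions $r=r_2/r_1$ and $s=s_2/s_1$ are invariant, and they satisfy $r_1^2(s^2-r^3)=s^2-r$. So $\CC(T)$ has degree at most $4$ over $\CC(r,s)$, which is therefore the whole invariant field.

Put $V=K_0(T)^\kappa$. A rational surface with quotient singularities has a decomposable diagonal, with rational coefficients. So $V$ embeds in $H^*(T,\QQ)$, and the projector $\frac14\sum_r\kappa^r$ is given by a kernel whose class lies in $V\boxtimes V$. This projector acts as the identity on coinvariants. Hence $V\boxtimes K_1(Z)$ maps onto $K_1(T\times Z)_\Lambda$. As $\kappa$ is central, $\Lambda$ acts on $V$. It remains to compute this action, which we can do in cohomology.

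We have $V=H^0\oplus NS(T)_\QQ\oplus H^4$, where $NS(T)_\QQ$ is the space of Hermitian forms on $\QQ(i)^2$. Write $l_\lambda=c_1(L_\lambda)$, which corresponds to the form $|\lambda|^2$. Then $NS(T)_\QQ$ has basis $l_x$, $l_y$, $l_{x+y}$, and $\ch(v_0)=l_{y-ix}-l_{y+ix}$.

The form $|y-ix|^2-|y+ix|^2$ is a nonzero multiple of $\operatorname{Im}(\bar xy)$, so it is fixed by $SL_2(\ZZ)$. Its class lies in $H^1(E)\otimes H^1(E)$, on which $a$ and $b$ act trivially. So $v_0$ is fixed by $\Lambda$. Its Chern character has self-intersection $-8$, so $\langle v_0,v_0\rangle\neq0$.

In the coinvariants $V_\Lambda$, the classes $l_x$, $l_y$, $l_{x+y}$, and $l_{x-y}$ are equal. By \eqref{eq:par} they are zero. Finally, $(a-1)l_y$ spans $H^4$ and $(b-1)l_x$ spans $H^0$. So $V_\Lambda$ is spanned by $v_0$.
\end{proof}

\begin{proposition}\label{prop:data}
There are data $Y$, $a_j$, $b_j$, and $v$ satisfying \eqref{eq:rel}, (F1), (F2), and (F3), for which $\chi$ has finite order on $F$.
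\end{proposition}
\begin{proof}
By Lemma \ref{lem:comm}, we can write $\Sigma^{-2}$ as a product of $g_0$ commutators in $\Lambda$. Put
\[g=g_0+6,\qquad N=4g,\qquad Y=T^N,\qquad v=v_0^{\boxtimes N}.\]
For $j\leq g_0$, let $a_j$ and $b_j$ be the entries of these commutators, acting on all $N$ factors at once. The product of their commutators is $\Sigma^{-2N}=\Sigma^{-8g}$.

For the six remaining indices, let $b_j$ be the identity. Let the $a_j$ be the five generators of $\Lambda$, acting on the first factor only, and the cyclic permutation of the factors. Then \eqref{eq:rel} holds.

The image of $F$ contains the action of $\Lambda$ on each factor separately. It is generated by these actions and the cyclic permutation. So $\chi$ has finite order on $F$, by Lemma \ref{lem:comm}. Lemma \ref{lem:v} gives (F1), and applying it to each factor in turn gives (F2). For (F3), note that $\kappa^2$ acts by $-1$ on the odd cohomology of $T$.
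\end{proof}

\subsection{The three conjectures}

Fix data as in Proposition \ref{prop:data}, and take $q_0$ and $\epsilon$ from Proposition \ref{prop:classes}. By Theorem A, each $\C_q$ is smooth, proper, and fractional Calabi-Yau. These properties pass to tensor products, so they hold for
\[\D=\C_{q_0}\otimes\perf E\qquad\text{and}\qquad\D'=\C_{q_0}\otimes\C_{2q_0}.\]
By Proposition \ref{prop:classes}(a), we have
\begin{equation}\label{eq:res}
j(\ch\epsilon)=\ch(v)\,\frac{dt}t+(\text{a class pulled back from }Y),
\end{equation}
both in Hochschild homology and in periodic cyclic homology. In both, $\ch(v)\neq0$.

We use two properties of Blanc's theory \cite{blanc}; see also \cite{ah}. For a smooth projective variety it gives the usual topological K-theory and Chern character. Also, $K^{\mathrm{top}}$ and its Chern character are compatible with external multiplication by classes in algebraic K-theory. This holds because both are obtained by topological realisation from algebraic K-theory and its multiplicative Chern character.

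\begin{proof}[Proof of Theorem B(a)]
Choose a nonzero class $r\in K^{\mathrm{top}}_{-1}(E)=H^1(E,\QQ)$. For a smooth projective variety, $HC^-_{-1}$ is the sum of the spaces $F^pH^{2p+1}$ of the Hodge filtration \cite{wei}. So for the curve $E$, the map $HC^-_{-1}(E)\to HP_{-1}(E)$ is an isomorphism. Let $\tilde r\in HC^-_{-1}(E)$ lift the Chern character of $r$. Its image $\bar r$ in $HH_{-1}(E)=H^1(E,\mathcal O)$ is nonzero, because a nonzero real class is not of type $(1,0)$.

The Chern character of $\epsilon$ lies in $HC^-_1(\C_{q_0})$. So $\ch(\epsilon)\boxtimes\tilde r$ is an element of $HC^-_0(\D)$. Its image in $HP_0(\D)$ is the Chern character of $\epsilon\boxtimes r\in K_0^{\mathrm{top}}(\D)$. Therefore
\[\ch(\epsilon)\boxtimes\bar r\in HH_0(\D)\]
is a Hodge class.

Now restrict along $j$ to $Y\times E\times\Gm$. By \eqref{eq:res}, the coefficient of $dt/t$ in our Hodge class is $\pm\ch(v)\boxtimes\bar r$, which is nonzero. But $K_0(Y\times E\times\Gm)=K_0(Y\times E)$. So the restriction of the Chern character of any object of $\D$ is pulled back from $Y\times E$, and has no term in $dt/t$. Hence our class is not a linear combination of such Chern characters.
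\end{proof}

\begin{proof}[Proof of Theorem B(b)]
Put $\alpha=\epsilon\boxtimes\delta_{2q_0}\in K_0(\D')$. Periodic cyclic homology satisfies the K\"unneth formula for smooth and proper categories \cite{mt}. So $\ch(\alpha)\neq0$, by \eqref{eq:res} and Proposition \ref{prop:delta}. For the same reason, $\alpha^{\boxtimes r}\neq0$ for every $r$.

By Proposition \ref{prop:classes}(b), we have $\{2\}\cdot\alpha=0$ in $K_1(\D')$. Let $X$ be any object of $\perf\D'$. As $\D'$ is proper, $\Hom(X,-)$ induces a $K_*(\CC)$-linear map $K_*(\D')\to K_*(\CC)$. Applying it gives
\[\langle X,\alpha\rangle\,\{2\}=0\quad\text{in }K_1(\CC)=\CC^\times\otimes\QQ.\]
As $2$ is not a root of unity, $\langle X,\alpha\rangle=0$. So $\alpha$ is numerically trivial, and both (D) and (V) fail for $\D'$.
\end{proof}

\begin{remark}
For a smooth projective variety, the Chern character of a class in $K_1$ is rational and lies in the sum of the spaces $F^pH^{2p-1}$, so it is zero. By \eqref{eq:res}, $\C_{q_0}$ is therefore not an admissible subcategory of the derived category of any such variety. This is why Theorem B says nothing about the classical conjectures, or about the geometric form of (H) in \cite{perry}.
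\end{remark}

\begin{remark}
Our construction does not produce a twist of infinite order. The twist in the Serre functor of $\C_q$ is controlled by the character $\chi$, and we know of no $Y$ for which $\chi$ has infinite order. What the examples show is that an approach to the question of Herschend, Iyama, and Grant cannot assume that smooth and proper fractional Calabi-Yau categories have the Hodge theory of projective varieties.
\end{remark}

\end{document}
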